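\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Os}{O^{*}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\title{Deciding rigid isotopy of real plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

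\begin{document}

\begin{abstract}
Two nonsingular real plane curves of degree $d$ are rigidly isotopic if they lie in the same connected component of the complement of the discriminant. We prove that deciding this relation is $\PSPACE$-complete. We also prove that in every large degree there is a rigid isotopy class that lies entirely within distance $2^{-2^{cd}}$ of the discriminant, and in which every integer equation has exponentially many digits. Both results follow from a construction of rigid isotopy classes that cannot leave a small neighbourhood of a family of line arrangements.
\end{abstract}

\maketitle

\section{Introduction}

The first part of Hilbert's sixteenth problem asks how the ovals of a nonsingular real plane curve of degree $d$ can be arranged. Its refined form, due to Rokhlin \cite{Rokhlin}, asks for a classification up to \emph{rigid isotopy}, that is, up to deformation through nonsingular real curves of the same degree. The answer is known for $d\le 6$ \cite{Nikulin,Kharlamov}. In these degrees a class is determined by the arrangement of the ovals and by whether the real part divides the complex curve.

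It is natural to look for a complete system of efficiently computable invariants in all degrees. Our first result shows that there is none, unless $\mathsf{P}=\PSPACE$.

\begin{theorem}[Deciding rigid isotopy]\label{thm:pspace}
Given two nonsingular ternary forms of the same degree by the lists of their integer coefficients, it is $\PSPACE$-complete to decide whether they define rigidly isotopic curves. This remains true for pairs of curves that are isotopic in $\RP^2$.
\end{theorem}

In particular, unless $\mathsf{NP}=\PSPACE$, neither the existence nor the nonexistence of a rigid isotopy always has a short certificate. The rest of the introduction states a metric counterpart of this theorem, compares both with earlier work, and outlines the proofs.

\subsection{How thin can a rigid isotopy class be?}
We give the space of real ternary forms of degree $d$ the Bombieri--Weyl norm, and write $\Sigma$ for the set of forms with a real singular point. The ratio $\|f\|/\dist(f,\Sigma)$ is the condition number that governs numerical algorithms for the topology of the zero set \cite{CKS}. One would like to represent each class by a well conditioned form, or by a form with small integer coefficients. Raffalli \cite{Raffalli} studies the forms that maximize the distance to $\Sigma$. Kaihnsa, Kummer, Plaumann, Sayyary Namin and Sturmfels \cite{Sextics} represent all $64$ classes of sextics with coefficients below $1.5\cdot10^{38}$.

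The general bounds are doubly exponential. Nabutovsky \cite{Nabutovsky} proved that a compact nonsingular affine hypersurface is rigidly isotopic to one whose ratio of diameter to reach is at most doubly exponential in a power of $d$. For plane curves, \cite[Theorem 4.1.2]{BPR}, applied to the polynomial $\mathcal D$ of Section~\ref{sec:disc}, gives in every class an integer form whose coefficients have $d^{O(d^2)}$ digits. We show that, for projective plane curves, two exponentials are needed.

\begin{theorem}[Thin classes]\label{thm:thin}
There is $c>0$ such that, for every large $d$, some rigid isotopy class of plane curves of degree $d$ has the following properties. For every form $f$ in the class:
\begin{enumerate}
\item $\dist(f,\Sigma)\le 2^{-2^{cd}}\|f\|$;
\item the curve has an oval whose interior contains no disk of radius $2^{-2^{cd}}$, for the round metric of $\RP^2$;
\item if $f$ has integer coefficients, one of them has at least $2^{cd}$ binary digits.
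\end{enumerate}
\end{theorem}

We do not close the gap between $2^{cd}$ and $d^{O(d^2)}$. Note also that the theorem concerns rigid isotopy classes. The same arrangement of ovals may have a well conditioned equation in another class.

\subsection{Limitations of the existing universality theorems}
To our knowledge, no hardness result and no doubly exponential lower bound was known for nonsingular plane curves. Orevkov and Kharlamov \cite{OK} estimated the number of classes. Curves with rich topology are known to be exponentially rare \cite{GW,DL}, which is an effect on a singly exponential scale.

The closest results concern other objects. Mn\"ev \cite{Mnev} proved universality for line arrangements. Goodman, Pollack and Sturmfels \cite{GPS} used repeated squaring to show that some order types need exponentially many digits, and Erickson \cite{Erickson} transferred these phenomena to polygons. Vakil \cite{Vakil} proved universality for families of plane curves with nodes and cusps. In all these settings the incidences or singularities persist by definition.

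A nonsingular curve obtained by smoothing $d$ lines has about $d^2/2$ degrees of freedom, while the lines have $2d$. Nothing obvious keeps the curve near an arrangement during a rigid isotopy. Keeping it there is the main difficulty.

\subsection{From line arrangements to rigid isotopy classes: sketch of the proofs}
We construct arrangements with only double and triple points that carry out a computation. They depend on an input $s\in\R^m$. A few of their triple points are only approximate: they are small triangles, whose signed size is the output $\varphi(s)$.

A curve near such an arrangement has one smoothing parameter at each double point. If it has a small oval near a triple point, it has one leading parameter there as well. None of these parameters can change sign during a rigid isotopy. We find a linear relation which expresses $\varphi(s)$, to first order, as a combination of \emph{all} the parameters with nonzero coefficients. We then choose the smoothing that makes every term positive. Each parameter is now bounded by a multiple of $\varphi(s)$, and the curve is trapped. As a result, the components of $\{\varphi>0\}$ give distinct rigid isotopy classes (Theorem~\ref{thm:main}).

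Several ingredients are classical. Repeated squaring is used as in \cite{GPS}. Triple points are produced by the group law of a cubic, as in the orchard problem \cite{BGS}, and the propagation along triangular grids resembles that in \cite{GT}. The linear relation plays the role of a stress in a tensegrity framework \cite{RW}. Its construction is a quantitative form of the link between connected matroids and bounded regions \cite{Crapo,Zaslavsky}. Double points are smoothed independently, as in Brusotti's theorem \cite{Brusotti}.

\section{Basic notions}

\subsection{The discriminant}\label{sec:disc}
We identify forms of degree $d$ with polynomials of degree at most $d$ in $x,y$. Nonsingular means nonsingular over $\mathbb C$. The Bombieri--Weyl norm is $O(3)$-invariant and agrees with the maximum norm of the coefficients up to a factor $2^{O(d)}$.

Let $M(f)$ be the matrix of the map $(g_0,g_1,g_2)\mapsto\sum g_i\,\partial_if$, from triples of forms of degree $2d-4$ to forms of degree $3d-5$. By Macaulay's theorem \cite{Macaulay}, $f$ is nonsingular if and only if this map is onto. So the singular real forms are the zeros of
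\[
\mathcal D(f):=\det\big(M(f)M(f)^{\top}\big).
\]
This is an integer polynomial of degree $O(d^2)$ with coefficients of size $2^{d^{O(1)}}$.

\begin{proposition}\label{prop:upper}
Rigid isotopy can be decided in polynomial space.
\end{proposition}

\begin{proof}
Canny \cite{Canny} showed that one can decide in polynomial space whether two rational points lie in the same component of a semialgebraic set defined over $\Z$. The set $\{(f,Y): M(f)M(f)^\top Y=\Id\}$ has a description of polynomial size, and it projects homeomorphically onto the set of nonsingular forms. It suffices to test whether $f$ is connected to $f'$ or to $-f'$.
\end{proof}

\subsection{Notation for estimates}
We write $X\lesssim Y$, or $X=\Os(Y)$, if $|X|\le 2^{d^{c}}Y$ for an absolute constant $c$. One such estimate may be iterated $d^{O(1)}$ times. Two numbers or points are \emph{separated} if their distance is $\gtrsim1$. Interpolation at $d^{O(1)}$ separated points of size $\lesssim 1$ loses a factor $\lesssim1$.

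The letter $\eta$ denotes a number with $0<\eta\le2^{-d^{K}}$. Here $K$ is an absolute constant, chosen after all the exponents $c$. Thus even $\Os(\eta^{1/d})$ is smaller than every quantity that we show to be $\gtrsim 1$.

\subsection{Small ovals near a triple point}
On the Euclidean plane $\{w\in\R^3: w_1+w_2+w_3=0\}$ the cubic $w_1w_2w_3$ is harmonic. In suitable polar coordinates it is a multiple of $\rho^3\cos3\theta$. The Laplacian $\nabla^2$ of $w_iw_j$ is $-2/3$ for $i\ne j$.

\begin{lemma}\label{lem:oval}
There are absolute constants $c_0,C>0$ with the following property. Let $H=\pm w_1w_2w_3+G$ on the disk $|w|\le2\vartheta\le 1$, with $\|G\|_{C^3}\le\varepsilon\le c_0\vartheta$. Suppose that a component $\Omega$ of $\{H>0\}$ lies in the disk $|w|\le\vartheta$. Then
\[
|G(0)|+|\nabla G(0)|\le C\varepsilon^2,\qquad \nabla^2G(0)\le C\varepsilon^2,\qquad \Omega\subset\{|w|\le C\varepsilon\}.
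\]
\end{lemma}

\begin{proof}
Let $z$ be a maximum point of $H$ in $\Omega$. At $z$ the Hessian of $H$ is negative semidefinite. The Hessian of the cubic is traceless, with norm proportional to $|z|$. Hence $|z|=O(\varepsilon)$ and $\nabla^2G(z)\le0$. From $\nabla H(z)=0$ we get $\nabla G(z)=O(\varepsilon^2)$. This gives the bounds on $\nabla G(0)$ and $\nabla^2G(0)$, and also
\[
G(w)=G(0)+O(\varepsilon^2|w|+\varepsilon|w|^2).
\]
Since $H(z)>0$, we have $G(0)\ge-O(\varepsilon^3)$. If $G(0)$ exceeded a large multiple of $\varepsilon^3$, then $H$ would be positive on the segment $[z,0]$ and on a ray from $0$ along which the cubic is positive. Then $\Omega$ would leave the disk $|w|\le\vartheta$. So $G(0)=O(\varepsilon^3)$.

At a point of $\overline\Omega$ farthest from the origin, $H=\partial_\theta H=0$. There $\rho^3=O(\varepsilon^3+\varepsilon^2\rho+\varepsilon\rho^2)$, so $\rho=O(\varepsilon)$.
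\end{proof}

\section{Geometry of a family of line arrangements}

We write lines as $\ell_i=a_ix+\beta_i-y$, with distinct slopes $a_i$. For a triple $p$ of lines and $i\in p$, put
\[
\pi_{p,i}:=\prod_{j\in p\setminus\{i\}}(a_i-a_j),\qquad \Delta_p:=\sum_{i\in p}\frac{\beta_i}{\pi_{p,i}}=\sum_{i\in p}\frac{\ell_i}{\pi_{p,i}} .
\]
The three lines are concurrent if and only if $\Delta_p=0$.

\subsection{Three collinear double points}
Most of our lines are the \emph{cubic lines} $L_a:\ y=ax+a^3$. We have
\[
L_a\cap L_b=\big(-(a^2+ab+b^2),\,-ab(a+b)\big),
\]
and $\Delta=a+b+c$ for the triple $L_a,L_b,L_c$. If these three lines meet at $(x,y)$, then $a,b,c$ are the roots of $t^3+xt-y$. The map $(x,y)\mapsto(k^2x,k^3y)$ sends $L_a$ to $L_{ka}$. For $k=-1$ we call it the \emph{mirror}.

The value of $3y-x+311$ at $L_a\cap L_b$ is the symmetric polynomial
\[
F(a,b)=(1-3a)\,b\,(a+b)+a^2+311 .
\]
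It vanishes at the three \emph{marked pairs} $(3,5)$, $(7,-9)$ and $(1,-13)$. The corresponding double points have abscissas $-49,-67,-157$ and lie on the line $y=x/3-311/3$. The gradients of $F$ at the marked pairs are $(-154,-104)$, $(140,220)$ and $(-440,50)$.

\begin{lemma}\label{lem:F}
Let $\Gamma=\{0\}\cup\pm\{1,3,5,7,9,13\}\cup\{\pm2^j/23:j\in\Z\}$. Up to order, the marked pairs are the only zeros of $F$ in $\Gamma^2$.
\end{lemma}

\begin{proof}
We have $F>0$ if $|a|\le1/3$, because $b(a+b)\ge-a^2/4$. We also have $F>0$ if $a,b<0$.

If $a$ belongs to a marked pair, the roots $b$ are the other two members of its triple among $\{3,5,-8\}$, $\{7,-9,2\}$, $\{1,-13,12\}$, and $-8,2,12\notin\Gamma$. For $a=9$ and $a=13$ there is no integer root, since $26\nmid392$ and $38\nmid480$. If $a$ is an integer in $\Gamma$, then $23\nmid1-3a$, so no root has denominator divisible by $23$.

Finally let $a=\pm2^i/23$ and $b=\pm2^j/23$ with $i\le j$. We may assume $a\neq-b$, since $F(a,-a)>0$. The three terms of $F=-3ab(a+b)+(a^2+ab+b^2)+311$ have $2$-adic valuations $2i+j$ (or $3i+1$ if $a=b$), $2i$ and $0$. The minimum is attained twice only if $i=0$, $j=0$ or $i=j=-1$. In these cases $|a|\le1/3$ or $|b|\le1/3$.
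\end{proof}

We compute $F(7+11t,-9-7t)=1407t^2+O(t^3)$. Three double points are collinear when the second divided difference of their $F$-values, with respect to $x$, vanishes. By the implicit function theorem there is an algebraic function
\begin{equation}\label{eq:gate}
\varrho(t)=\kappa t^2+O(t^3),\qquad\kappa\ne0,
\end{equation}
such that the double points of $(3,5)$, $(7+11t,-9-7t)$ and $(1+\varrho(t),-13)$ are collinear for small $t$. This is the only nonlinear operation that we need.

\subsection{Programs and their arrangements}
Fix $r=10^4$ and a large absolute constant $\Lambda\in\mathbb N$, to be chosen in Section~\ref{sec:separation}. Let $h$ be an integer with $2^h\ge100r$.

A \emph{program} of size $n$ has \emph{scales} $k_i=23\cdot2^{h+\Lambda i}$, for $1\le i\le n$. At each scale $k$ it has six \emph{terminals} $3k,5k,7k,-9k,k,-13k$. The terminals $z$ receive \emph{displacements} $\tau(z)$, in some order, by rules of three kinds.
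\begin{itemize}
\item \emph{Input}: $\tau(z)=s_\nu$. Each coordinate of $s\in\R^m$ is assigned in this way exactly once.
\item \emph{Link}: $\tau(z)=c+\sum\pm\tau(z_\nu)$. Here $c\in\{0,1\}$, and the sum has at most $11$ earlier terminals, with repetitions allowed.
\item \emph{Gate}: $\tau(k)=k\varrho(t/k)$. Here $t$ is an earlier displacement, and the terminals $3k,5k,7k,-9k,-13k$ have been linked to $0,0,11t,-7t,0$.
\end{itemize}
At the scales $k_1$ and $k_2$ all six displacements are linked to $0$. These two scales and the scales with a gate are called \emph{active}. One terminal $z_*$ is the output, and we put $\varphi(s):=\tau(z_*)$.

The arrangement consists of the following lines. We name a cubic line by its slope.

\smallskip\noindent\emph{The central interval.} This is the set $I$ of integers in $[-R,R]$ or in $[-R,R+1]$, where $3\cdot2^h\le R\le3\cdot2^h+r+1$.

\smallskip\noindent\emph{Blocks.} The block with \emph{centre} $z$ is the set of slopes $z+\tau(z)+\iota\{0,1,\dots,r\}$, where $\iota=\pm1$. With every block $B$ we include $-B$, whose centre and displacement are $-z$ and $-\tau(z)$. The centres are as follows.
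\begin{itemize}
\item The terminals. For these, $\iota$ is the sign of the corresponding partial derivative of $F$ at the marked pair. For the remaining centres $\iota=1$.
\item The powers $2^j$ with $h+2\le j\le J$, with displacement $0$. We call their blocks \emph{constant}. The integer $J$ is any bound for the exponents used below.
\item The vertices of one \emph{cycle} for each link, and of one more cycle for the \emph{test} relation $\tau(z_*)=0$. The test relation is in general false.
\end{itemize}

To define the cycle of a relation, write it as $\sum\pm\tau(z_\nu)=\mathrm{const}$, with at most $12$ terms. Let $w_1,\dots,w_l$ consist of the numbers $\pm z_\nu$, followed by the terms of their binary expansions with the opposite signs. Then $\sum w_j=0$ and $l\le120$. Take the next $2l+1$ unused numbers of the form $2^{h+\Lambda\nu}$ with $\nu>n$, and call them $M_1<\dots<M_{2l}<M_0$. Starting at $M_0$, make the closed walk with steps
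\[
M_1,M_2,w_1,\ M_3,M_4,w_2,\ \dots,\ M_{2l-1},M_{2l},w_l,\ -M_1,-M_2,\dots,-M_{2l}.
\]
Each vertex other than $M_0$ is a new centre. Its displacement is the sum of the displacements of the preceding steps.

A step $w$ from $u$ to $u'$ gives an \emph{edge} $(u,w,-u')$, consisting of three centres with sum zero. We also call $(-u,-w,u')$ an edge. The displacements on an edge add up to $0$, except at the last step of a cycle. There they add up to $0$ or $\pm1$ for a link, and to $\pm\varphi(s)$ for the test.

\smallskip\noindent\emph{Transversals.} At an active scale, the three marked pairs of displaced terminals give three collinear double points. We add the line $N$ through them and its mirror image $\overline N$.

\smallskip
Let $d$ be the total number of lines, and let $f_s=\prod\ell_i$ be their product. For the least possible $J$ there are $O(n)$ lines outside $I$.

\begin{definition}
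A program is \emph{admissible} if, on the cube $S=\{|s|_\infty\le10\eta\}$, all terminals have $|\tau|\le11$, we have $|\varphi|,|\nabla\varphi|\le\eta$, and $\varphi<0$ on $\partial S$. When $m=0$, the set $S$ is a point and $\partial S$ is empty.
\end{definition}

Until Section~\ref{sec:consequences}, the program is admissible and $s\in S$. It has at most $d$ steps. So the lines are defined on a ball of radius $\gtrsim1$ around $s=0$, and their derivatives in $s$ of order at most two are $\lesssim1$.

Let $T$ be the set of the following triples:
\begin{itemize}
\item[(a)] the triples of distinct cubic lines with $|a+b+c|<1/2$;
\item[(b)] seven triples at each active scale: $N$ with each marked pair, the three mirror images of these, and $\{N,\overline N,L_0\}$.
\end{itemize}
A \emph{node} is a pair of lines that lies in no triple of $T$. A triple of type (a) is \emph{primary} if it is contained in $I$, or if it has one slope in each of $B$, $-B$ and $I$ for some block $B$.

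\subsection{Absence of other incidences}\label{sec:separation}
In this subsection $o(1)$ refers to $\Lambda\to\infty$, uniformly in all other data.

\begin{lemma}\label{lem:sums}
For $\Lambda$ large, the centres are distinct. A triple of type \textup{(a)} is primary, or lies in the union of $I$ and the constant blocks, or has one slope in each block of an edge.
\end{lemma}

\begin{proof}
We first find all relations $z+z'+z''=0$ among the centres and $0$ in which some term is neither $0$ nor a signed power of two.

Suppose that no cycle vertex other than a starting point occurs. A terminal is not $\pm2^i\pm2^j$, since none of $23,69,115,161,207,299$ has the form $2^i\pm1$. A sum of two terminals is divisible by $23$, so it is not a power of two. Three terminals of one scale do not add up to zero, by parity. Terminals of different scales cannot cancel. Only $(z,-z,0)$ remains.

Otherwise let $z=u\ne M_0$ be a vertex of the last cycle for which such a vertex occurs. Then $M_0<u=(1+o(1))M_0$. Each other term is, up to sign, a vertex of this cycle, a power of two, or $o(M_1)$. If neither of them is a vertex up to sign, both equal $-M_0/2$, which is impossible. If one of them is a vertex $u'$, the other is $-2M_0$, which is again impossible.

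So $z'=-u'$ for a vertex $u'$, and $z''=u'-u$. Suppose that $u$ and $u'$ are distinct and not adjacent. One of the two arcs between them has at most $2l$ steps $\pm M_j$, and no two of these cancel. This arc has at least two steps, and any two steps $w_j$ are separated by at least two others. Hence $u'-u=\pm M_j+\rho$ for some $j\ge 1$, with $0<|\rho|=o(M_j)$. This number is neither a centre nor zero. So the relation is $(u,-u,0)$ or an edge. The case $z''=0$ also shows that the centres are distinct.

Now take a triple of type (a) with a slope in a nonconstant block. Replace its slopes by their centres, using $0$ for $I$. The sum of the centres is at most $4R$ in absolute value. Nonconstant centres are multiples of $D=2^{h+\Lambda}\ge100R$, of size at least $23D$. If all three centres are multiples of $D$, their sum is zero, and we use the relations found above. Otherwise exactly one centre is not a multiple of $D$. Its size is at most $D/2$, so the other two are opposite. Then the third slope has size at most $r+1$, and the triple is primary.
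\end{proof}

It follows that $T$ does not depend on $s$, and that
\begin{equation}\label{eq:defect}
\Delta_p=e_p\,\varphi(s)\qquad(p\in T)
\end{equation}
for a nonzero vector $e\in\{0,\pm1\}^T$. We call the triples with $e_p\neq0$ the \emph{test triples}. They come from the last step of the test cycle.

\begin{lemma}\label{lem:separation}
For $\Lambda$ large, the coefficients of the lines are $\lesssim1$, their slopes are separated, and $|\Delta_p|\gtrsim1$ for every triple $p\notin T$.
\end{lemma}

\begin{proof}
The coefficients are $2^{O(d)}$. For cubic lines the other claims follow from Lemma~\ref{lem:sums} and the definition of $T$. A transversal at scale $k$ has the equation
\[
\pm y=(\tfrac13+o(1))\,kx-(\tfrac{311}{3}+o(1))\,k^3 .
\]

Every centre is a signed sum of boundedly many powers of two. The set of signed sums of a bounded number of powers $2^j$, $j\in\Z$, is closed. Indeed, along a convergent sequence the terms that tend to infinity must eventually cancel. This set does not contain $\pm23/3$. Hence, for slopes $a,b$ of cubic lines and any scale $k$,
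\begin{equation}\label{eq:third}
a/k\ \text{ and }\ (a+b)/k\ \text{ stay at distance }\ge c>0\text{ from }\pm1/3 .
\end{equation}
In particular, all slopes are separated.

\emph{One transversal.} By symmetry we consider $L_a,L_b,N$. The height of $L_a\cap L_b$ above $N$ is $k^3F_N(a/k,b/k)/3$, where the polynomial $F_N$ has coefficients within $o(1)$ of those of $F$. Suppose that $F_N(a/k,b/k)\to0$ along a sequence with $\Lambda\to\infty$. The numbers $a/k$, $b/k$, $-(a+b)/k$ are the roots of a cubic $t^3-\mu t-\upsilon$.

If $\mu\to\infty$, then $\upsilon/\mu\to-1/3$. The root of least modulus satisfies $t^2\le2\mu/3$ and $t=-\upsilon/(\mu-t^2)$. So it is bounded, and it tends to $1/3$. This contradicts \eqref{eq:third}.

Otherwise a subsequence of $(a/k,b/k)$ converges to a zero of $F$ in $\Gamma^2$. By Lemma~\ref{lem:F}, the slopes $a,b$ eventually lie in the two blocks of a marked pair at scale $k$, with offsets $j,j'\in\{0,\dots,r\}$. By the choice of the signs $\iota$,
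\[
F_N(a/k,b/k)=(1+o(1))\,\big(|\partial_aF|\,j+|\partial_bF|\,j'\big)/k .
\]
This is $\gtrsim1$ unless $j=j'=0$, in which case the triple belongs to $T$.

\emph{Two transversals.} Transversals of scales $k>k'$ meet at a point with $x=(311+o(1))k^2$ and $y=(\pm\frac13+o(1))k'x$. The height of $L_a$ above this point is $a(x+a^2)-y$. If this were $o(k'x)$, then $a/k'$ would tend to $\pm1/3$, contradicting \eqref{eq:third}. The lines $N$ and $\overline N$ meet at $(x,0)$ with $x=(311+o(1))k^2$, and there $L_a$ has height at least $|a|$.

\emph{Three transversals.} Two transversals meet at abscissa $(311+o(1))k^2$, where $k$ is the larger of their scales. If the largest scale in the triple occurs once, two of the three abscissas are separated. If it occurs twice, the third line has height $\gtrsim1$ at $N\cap\overline N$.
\end{proof}

We now fix $\Lambda$. No four lines have all their triples in $T$. So two triples of $T$ share at most one line, and the nodes and triple points are pairwise separated.

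\subsection{First order rigidity}
In the rest of this section we take $s=0$. A \emph{deformation} $\delta$ assigns to each line an affine function $\delta_i(x)$, to be added to $\ell_i$. Let $x_p$ be the abscissa of the intersection of two lines of $p$, and put
\[
(A\delta)_p:=\sum_{i\in p}\frac{\delta_i(x_p)}{\pi_{p,i}}\qquad(p\in T).
\]
This is the derivative of $\Delta_p$ along $\delta$. On test triples this holds up to an error $\Os(\eta|\delta|)$.

For a node $q=\{i,j\}$, define $v_q\in\R^T$ by the same formula. Use $1/\ell_j$, restricted to the $i$-th line, in place of $\delta_i$. Use $1/\ell_i$ in place of $\delta_j$, and zero for the other lines.

Let $\TT$ be the span of the infinitesimal projective transformations and of the derivatives of the arrangement with respect to $s$. Put $V:=A(\TT^\perp)$. By \eqref{eq:defect} and admissibility, $A\delta=\Os(\eta|\delta|)$ for $\delta\in\TT$.

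A polynomial $\psi(t,x)$, affine in $x$, deforms $L_a$ by $\psi(a,\cdot)$. For three cubic lines through $(x,y)$, the number $(A\psi)_p$ is the coefficient of $t^2$ in the remainder of $\psi$ modulo $t^3+xt-y$. It vanishes for
\[
1,\quad t,\quad x,\quad xt,\quad t^3,\quad xt^3,\quad t^4+xt^2,\quad t^6+xt^4,
\]
which span the projective deformations. It also vanishes for
\begin{equation}\label{eq:psi}
\begin{aligned}
\psi_1&=t^7+2xt^5&&\equiv(x^3+y^2)\,t-x^2y,\\
\psi_2&=2t^9+3xt^7&&\equiv-(x^4+3xy^2)\,t+x^3y+2y^3 .
\end{aligned}
\end{equation}
Let $\Psi$ be the span of these ten polynomials. The polynomial $\chi=x+3t^2$ changes the slope of a cubic line at unit speed. It does not lie in $\Psi$, since $(A\chi)_p=3$.

A deformation of the cubic lines is \emph{standard} if, for some $\psi\in\Psi$, it equals $\psi$ on $I$ and $\psi+\dot\tau_B\chi$ on each block $B$, where $\dot\tau_{-B}=-\dot\tau_B$. We put $\dot\tau_I=0$. For a standard deformation and a triple $p$ of type (a), the number $(A\delta)_p$ is the sum of the three numbers $\dot\tau$, up to $\Os(\eta|\delta|)$ on test triples. Since $\psi_1,\psi_2$ are odd in $t$, a standard deformation is mirror symmetric once its projective part is subtracted.

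\begin{lemma}\label{lem:standard}
Let $X$ be a set of at most two lines. Suppose that $|(A\delta)_p|\le\zeta$ for all primary triples disjoint from $X$. Then, on the cubic lines outside $X$, the deformation $\delta$ is within $\Os(\zeta)$ of a standard one.
\end{lemma}

\begin{proof}
All equalities between deformations below hold up to $\Os(\zeta)$. We use repeatedly that the equations of two triples through a line determine its deformation from those of the other lines.

\emph{Three runs.} Let $a+b+c=0$. Consider three disjoint runs of slopes
\[
a_i=a+i,\qquad b_i=b+i,\qquad c_i=c+i\qquad(|i|\le11).
\]
Suppose that they avoid $X$ and that the triples $\{a_i,b_j,c_{-i-j}\}$ are primary. Choose the deformations of $a_0,a_1,b_{-1},b_0,b_1$ freely. Impose one equation on each of $c_1$ and $c_{-2}$. Then each of
\[
c_0,\ c_{-1},\ a_{-1},\ a_2,\ b_2,\ a_{-2},\ b_{-2},\ c_2
\]
lies in two triples with earlier lines. So does each line of index $\pm(j+1)$, for $j\ge2$: use the pairs of indices $(\mp1,\mp j)$ and $(\mp j,\mp1)$ in the other two runs. The selected equations form a triangular system. Its solution space has dimension $12$, and $\delta$ is within $\Os(\zeta)$ of it.

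This space contains the deformations that equal $\psi+\dot\tau_a\chi$, $\psi+\dot\tau_b\chi$, $\psi+\dot\tau_c\chi$ on the three runs, where $\psi\in\Psi$ and $\dot\tau_a+\dot\tau_b+\dot\tau_c=0$. They form a space of dimension $12$, because these polynomials have degree at most $9$ in $t$ and $\chi\notin\Psi$. So $\delta$ has this form on the runs.

\emph{The interval.} Take $(a,b,c)=(100j,200j,-300j)$, with $j\in\{1,4,16\}$ chosen so that the runs avoid $X$. We enlarge the runs by induction on their radius $\rho\ge11$, ignoring the lines of $X$. A line of index $\pm(\rho+1)$ completes $\rho$ ordered pairs from the other two runs. At most four pairs meet $X$, and at most three give a triple with a repeated slope. At least two distinct triples remain, so the formula for $\delta$ extends to this line.

At radius $4900$ all three runs contain $[-100,100]$. Hence $\dot\tau_a=\dot\tau_b=\dot\tau_c$, and all three vanish. The same induction with $a=b=c=0$ now gives $\delta=\psi$ on $I\setminus X$.

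\emph{The blocks.} Subtract $\psi$. Choose runs in $B$, $-B$ and $I$ as in the first step. This is possible because there are three pairwise disjoint choices. Since $\delta$ vanishes on the run in $I$, it equals $\dot\tau_B\chi$ and $-\dot\tau_B\chi$ on the other two. Every further line of $B\setminus X$ lies in two triples with the run in $-B$ and with $I\setminus X$. The same holds with $B$ and $-B$ exchanged.
\end{proof}

\begin{proposition}\label{prop:rigid}
The following estimates hold.
\begin{enumerate}
\item $\dist(\delta,\TT)\lesssim\max\{|(A\delta)_p|:e_p=0\}$ for every $\delta$. In particular $\dist(e,V)\gtrsim1$.
\item $\dist(v_q,V)\gtrsim1$ for every node $q$.
\item For every partition $T=T_1\sqcup T_2$ into nonempty sets there is $v\in V$ with $|v|\le1$ and $\dist(v\mathbf 1_{T_1},V)\gtrsim1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\zeta$ be the maximum. We work up to errors $\Os(\zeta)$. By Lemma~\ref{lem:standard}, $\delta$ is standard on the cubic lines. After subtracting a projective deformation, $\psi=c_1\psi_1+c_2\psi_2$.

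The first constant block has a triple with two slopes in $I$. The triples $\{2^j,2^j+1,-2^{j+1}-1\}$ join consecutive constant blocks. So $\dot\tau=0$ on all constant blocks. The edges now express the $\dot\tau$ of the cycle vertices through those of the terminals. They also show that the latter satisfy the linearized links. In particular $\dot\tau=0$ at the scales $k_1$ and $k_2$.

Let $y=\alpha x+\beta$ be the transversal $N$ at one of these two scales $k$. At each of its three marked double points, $\delta_N$ must equal the remainder of $\psi$ evaluated at $t=\alpha$. On $N$ the two remainders in \eqref{eq:psi}, evaluated at $t=\alpha$, are $(\alpha^3-\beta)x^2$ and $-(\alpha^3-\beta)x^3$, up to affine functions. Here $\alpha^3-\beta\gtrsim1$, and the three abscissas have sum $-273k^2$. Taking the second divided difference gives $c_1+273k^2c_2=0$. As this holds for $k=k_1$ and $k=k_2$, we get $\psi=0$.

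Subtract the derivative in $s$ that has the same $\dot\tau$ at the inputs. Following the program, all $\dot\tau$ vanish. At a gate we use that the linearized collinearity condition has a coefficient $\gtrsim1$ at the terminal $k$. Finally the deformations of the transversals vanish.

If $\delta\perp\TT$ and $|A\delta-e|\le\zeta$, we obtain $|\delta|\lesssim\zeta$. Hence $1\le|e|\lesssim\zeta$.

(2) Let $q=\{i,j\}$ and $|A\delta+v_q|\le\zeta$. Apply Lemma~\ref{lem:standard} with $X=q$. We claim that, after possibly exchanging $i$ and $j$, the function $1/\ell_j$ is within $\Os(\zeta)$ of an affine function at three triple points of the $i$-th line.

If $i$ is a cubic line, use three primary triples through it. None of them contains $j$, since $q$ is a node. Otherwise both lines are transversals, and they are not mirror images. Subtract a projective deformation to make $\delta$ symmetric on the cubic lines, and compare the three marked triples of $i$ with their mirror images. This proves the claim.

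The second divided difference of $1/\ell_j$ at these three points is $\gtrsim1$. Hence $\zeta\gtrsim1$.

(3) Let $\zeta\in[\eta,1]$ be such that $\dist(v\mathbf 1_{T_1},V)\le\zeta|v|$ for all $v\in V$. The same then holds for $T_2$. We must show that $\zeta\gtrsim1$.

For a line $i$, let $\delta^i$ be the deformation equal to $1$ on $i$ and to $0$ elsewhere. There is $\delta'\perp\TT$ with
\[
A\delta'=(A\delta^i)\mathbf 1_{T_1}+\Os(\zeta),
\]
and $|\delta'|\lesssim1$ by (1).

Let $i$ be a cubic line. By Lemma~\ref{lem:standard}, $\delta'$ is standard outside $i$. So, on the primary triples through $i$, the numbers $\pi_{p,i}(A\delta')_p$ are the values of an affine function at $x_p$, up to $\Os(\zeta)$. These values are $1$ on $T_1$ and $0$ on $T_2$. There are at least three such triples. If they meet both parts, two lie in the same part, the function is nearly constant, and $\zeta\gtrsim1$.

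So we may assume that the primary triples through each line lie in one part. They form a connected hypergraph on the cubic lines, so they all lie in one part, say $T_2$. Then every $\delta'$ as above is standard up to $\Os(\zeta)$. Take $p\in T_1$.

Suppose that $p$ has type (a). There is another triple $p'\in T$ on which $A$ takes the same value up to sign, for all standard deformations and up to the error on test triples. One can take the mirror image of $p$, unless $p$ contains the slope $R+1$. In that case $p=\{R+1,b,c\}$ with $b\in I$ and $c$ in a constant block, and we take $p'=\{R,b+1,c\}$. Choose $i\in p\setminus p'$. Then $|(A\delta')_p|\gtrsim1-\Os(\zeta)$, while $(A\delta')_{p'}=\Os(\zeta)$. So $\zeta\gtrsim1$.

Suppose that $p$ has type (b), and let $i$ be a cubic line of $p$. Then $A\delta'=\Os(\zeta)$ on the six other triples of its scale. Subtract the projective part of $\delta'$. One of $N,\overline N$ satisfies all three of its marked equations, and the other satisfies at least two. So their deformations are mirror images up to $\Os(\zeta)$. Hence all seven equations hold up to $\Os(\zeta)$, and again $\zeta\gtrsim1$.
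\end{proof}

\subsection{A linear relation involving every singular point}

\begin{proposition}\label{prop:stress}
There are a vector $\lambda\in V^\perp$, a deformation $\delta^\sharp$ and a diagonal matrix $W$ with entries in $[1,2]$, such that $|\lambda|,|\delta^\sharp|\lesssim1$ and
\[
e+A\delta^\sharp=W\lambda,\qquad \lambda\cdot e\gtrsim1,\qquad|\lambda_p|\gtrsim1,\qquad|\lambda\cdot v_q|\gtrsim1
\]
for all $p\in T$ and all nodes $q$. They can be approximated in time polynomial in $d$ and in the number of digits required.
\end{proposition}

\begin{proof}
Let the columns of $U$ be an orthonormal basis of $V^\perp$. Put $\Pi=U(U^\top WU)^{-1}U^\top$. Then $0\le\Pi\le W^{-1}$, the kernel of $\Pi$ is $V$, and $u-W\Pi u\in V$ for all $u$. In particular $|\Pi u|\ge\dist(u,V)/2$.

Set $\lambda=\Pi e$. Then $W\lambda=e+A\delta^\sharp$ for some $\delta^\sharp\perp\TT$, and $|\delta^\sharp|\lesssim1$ by Proposition~\ref{prop:rigid}(1). Moreover $\lambda\cdot e=\lambda^\top W\lambda\gtrsim1$. It remains to choose $W$.

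Proposition~\ref{prop:rigid} provides $\gamma\gtrsim1$, with $\gamma\le1$, such that the following holds for every $W$. Each of $\Pi e$ and $\Pi v_q$ has a coordinate of size at least $\gamma$. For each nontrivial partition of $T$, there are $p\in T_1$ and $p'\in T_2$ with $|\Pi_{pp'}|\ge\gamma$. Indeed, for $v\in V$ we have $\Pi(v\mathbf 1_{T_1})=-\Pi(v\mathbf 1_{T_2})$, and the coordinates of this vector involve only such entries of $\Pi$.

We consider the $M\le d^2$ vectors $u$ that are either coordinate vectors or vectors $v_q$. We grow a set of \emph{good} vectors satisfying $|u\cdot\Pi e|\ge\mu$. Initially $W=\Id$, $\mu=\gamma$, and one coordinate vector is good. If some vector is not good, the preceding paragraph gives a good coordinate $p$ and a vector $u'$ that is not good, with $|(\Pi u')_p|\ge\gamma$. We treat the coordinate vectors first.

Changing the $p$-th entry of $W$ by $\xi$ replaces $u\cdot\Pi e$ by
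\[
u\cdot\Pi e-\xi'\,(\Pi u)_p(\Pi e)_p,\qquad\xi'=\frac{\xi}{1+\xi\Pi_{pp}} .
\]
Try $M+1$ equally spaced values in $[1,2]$ for this entry. The corresponding numbers $\xi'$ lie in $[-2,1]$, at mutual distance at least $1/(4M)$. For a good $u$, the affine function above has size at least $\mu$ at $\xi'=0$. For $u=u'$, its slope has size at least $\gamma\mu$. In both cases it has size less than $\gamma\mu/(100M)$ for at most one of the values tried.

So some value makes $u'$ good and keeps the others good, with $\mu$ replaced by $\gamma\mu/(100M)$. After at most $M$ steps all vectors are good, and $\mu\gtrsim1$.

This procedure uses polynomially many operations on matrices with condition number $\lesssim1$. Its choices need only be correct up to a constant factor. So polynomial precision suffices.
\end{proof}

\section{Geometry of the nearby curves}

This section is devoted to the following theorem.

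\begin{theorem}\label{thm:main}
Consider an admissible program. To each $s\in S$ with $\varphi(s)>0$ one can attach a rigid isotopy class $\KK(s)$ of degree $d$, which depends only on the component of $s$ in $\{\varphi>0\}$. These classes all have the same isotopy type in $\RP^2$, and they have the following properties.
\begin{enumerate}
\item Every form in $\KK(s)$ is $\pm f\circ\gamma$, where $\gamma\in GL_3(\R)$ and $\|f-f_0\|\lesssim\eta$. Moreover, $f$ has an oval within distance $\Os(\eta)$ of each triple point of $T$.
\item Suppose that $I=[-R,R+1]\cap\Z$, and that $R=3\cdot2^h$ is at least ten times the number of lines outside $I$. Then different components give different classes.
\item Given approximations of $s$, an integer form in $\KK(s)$ can be computed in time polynomial in $d$ and $\log(1/\varphi(s))$.
\end{enumerate}
\end{theorem}

\subsection{The type of a smoothing}
With $\lambda$ as in Proposition~\ref{prop:stress}, put
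\[
\sigma_p:=\sign\lambda_p,\qquad\sigma_q:=-\sign(\lambda\cdot v_q).
\]
Let $\mathcal B$ be the ball $\|f-f_0\|\le\eta^{1/3}$, and let $f\in\mathcal B$ be nonsingular.

For $p\in T$, let $u_i=\ell_i/\pi_{p,i}$ for $i\in p$, where the lines are those of $f_s$. Then $\sum u_i=\Delta_p$. We use the coordinates $w_i=u_i-\Delta_p/3$ near $p$, and call $w=0$ the centre of $p$. Write $f_s=E_p\,u_1u_2u_3$ and put $H_p=f/E_p$. For a node $q=\{i,j\}$, write $f_s=E_q\,\ell_i\ell_j$ and put $H_q=f/E_q$. By Lemma~\ref{lem:separation}, there is $\vartheta\gtrsim1$ such that $|E_p|$ and $|E_q|$ are $\gtrsim1$ on the disks of radius $2\vartheta$ around the corresponding points.

We say that $f$ \emph{has type $\sigma$} if:
\begin{itemize}
\item for each $p\in T$, the set $\{\sigma_pH_p>0\}$ has a component in the disk $|w|\le\vartheta$;
\item for each node $q$, the unique critical point of $H_q$ near $q$ has a critical value of sign $\sigma_q$.
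\end{itemize}
By Lemma~\ref{lem:oval}, such a component lies within $\Os(\eta^{1/3})$ of the centre, far from the boundary of the disk. The critical values do not vanish, since $f$ is nonsingular. Hence having type $\sigma$ is an open and closed condition on the nonsingular forms in $\mathcal B$, and it does not depend on $s\in S$.

\subsection{The confinement estimate}

\begin{lemma}\label{lem:adjoint}
Let $g$ be a form and let $\varepsilon=\|g\|+|\varphi(s)|\le1$. Suppose that $g$ and $\nabla g$ are $\Os(\varepsilon^2)$ at the centre of every $p\in T$. Then
\begin{equation}\label{eq:adjoint}
g=f_s\cdot\Big(c+\sum_i\frac{\delta_i}{\ell_i}+\sum_{q=\{i,j\}}\frac{\theta_q}{\ell_i\ell_j}\Big)+\Os(\varepsilon^2).
\end{equation}
Here $c$ is a scalar, $\delta$ is a deformation, $\theta_q$ is the value of $g/E_q$ at the node $q$, and all three are $\lesssim\varepsilon$.
\end{lemma}

\begin{proof}
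Subtract from $g$ the terms containing $\theta_q$. Each of them is divisible by two lines of any given $p\in T$. So the difference still satisfies the hypothesis, and it vanishes at all nodes.

On the $i$-th line, $f_s/\ell_i$ is a polynomial in $x$ of degree $d-1$. It has one root at each node. For each triple through $i$ it has two roots, counted with multiplicity, within $\Os(|\varphi(s)|)$ of the centre. Divide the restriction of the difference by this polynomial. The quotient is an affine function $\delta_i$. By Hermite interpolation, the remainder is $\Os(\varepsilon^2)$.

Now subtract $\sum\delta_if_s/\ell_i$, and then the multiple of $f_s$ that removes the monomial $y^d$. What is left has degree at most $d-1$ in $y$, and its restrictions to all $d$ lines are $\Os(\varepsilon^2)$. Interpolating on $d+1$ vertical lines far from all intersection points, we see that it is $\Os(\varepsilon^2)$.
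\end{proof}

Let $\Tan$ be the space of forms $f_0\cdot(c+\sum\delta_i/\ell_i)$ with $c\in\R$ and $\delta\in\TT$. It is the image of the differential of $(\gamma,s)\mapsto f_s\circ\gamma$ at $(\Id,0)$. From such a form we recover $\delta_i$ by restriction to the $i$-th line. Four lines of $I$ in general position then give the projective part, and the input blocks give the variation of $s$. These steps lose a factor $\lesssim1$. By the inverse function theorem, the map
\[
\Theta(\gamma,s,g):=(f_s+g)\circ\gamma,\qquad g\perp\Tan,
\]
is a diffeomorphism on a neighbourhood of $(\Id,0,0)$ of radius $\gtrsim1$, with bi-Lipschitz constant $\lesssim1$.

\begin{proposition}\label{prop:trap}
Let $s\in S$, $g\perp\Tan$ and $\|g\|\le\sqrt\eta$. If $f_s+g$ is nonsingular of type $\sigma$, then
\[
\varphi(s)>0\qquad\text{and}\qquad\|g\|\lesssim\varphi(s).
\]
\end{proposition}

\begin{proof}
Put $\varphi=\varphi(s)$ and $\varepsilon=\|g\|+|\varphi|$. Then $\varepsilon>0$, because $f_s$ is singular. For $p\in T$ we have $H_p=w_1w_2w_3+G_p$, where
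\[
G_p=\frac{\Delta_p}{3}(w_1w_2+w_2w_3+w_3w_1)+\frac{\Delta_p^3}{27}+\frac{g}{E_p},\qquad\|G_p\|_{C^3}\lesssim\varepsilon .
\]
Apply Lemma~\ref{lem:oval} to $\sigma_pH_p$. It shows that $g$ satisfies the hypothesis of Lemma~\ref{lem:adjoint}, and that $\sigma_p\nabla^2G_p(0)\le\Os(\varepsilon^2)$.

Insert \eqref{eq:adjoint} in $g/E_p$. The terms with a pole on the line $i\in p$ give $u_ju_k/\pi_{p,i}$, where $\{j,k\}=p\setminus\{i\}$, multiplied by
\[
\delta_i+\sum_{q=\{i,i'\}}\theta_q/\ell_{i'} .
\]
The other terms are multiples of $u_1u_2u_3$, and contribute $\Os(\varepsilon^2)$ to the Laplacian at the centre. Replacing the arrangement at $s$ by the one at $0$ costs $\Os(\eta\varepsilon)$. Therefore
\[
-\tfrac32\nabla^2G_p(0)=Y_p+\Os(\sqrt\eta\,\varepsilon),\qquad\text{where}\quad Y:=\varphi e+A\delta+\sum_q\theta_qv_q .
\]
At a node $q$, the critical value of $H_q$ is $\theta_q+\Os(\varepsilon^2)$. So the type condition gives
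\[
\sigma_pY_p\ge-\Os(\sqrt\eta\,\varepsilon),\qquad\sigma_q\theta_q\ge-\Os(\sqrt\eta\,\varepsilon).
\]

Since $\lambda\perp V$, we have
\[
\sum_p\lambda_pY_p-\sum_q(\lambda\cdot v_q)\,\theta_q=(\lambda\cdot e)\,\varphi+\Os(\eta\varepsilon).
\]
By the choice of $\sigma$, every term on the left is nonnegative up to $\Os(\sqrt\eta\,\varepsilon)$. All the coefficients are $\gtrsim1$ in absolute value, and $\lambda\cdot e>0$. Writing $\varphi^+=\max(\varphi,0)$, we get
\[
|Y|+|\theta|+|\varphi|\lesssim\varphi^++\sqrt\eta\,\varepsilon .
\]
The same bound then holds for $|A\delta|$, hence for $\dist(\delta,\TT)$ by Proposition~\ref{prop:rigid}(1). By \eqref{eq:adjoint} it holds for $\dist(g,\Tan)=\|g\|$. Thus $\varepsilon\lesssim\varphi^++\sqrt\eta\,\varepsilon$. Absorbing the last term gives $0<\varepsilon\lesssim\varphi^+$.
\end{proof}

\subsection{Projective images}
For $\gamma\in GL_3(\R)$, let $\cond\gamma$ be the ratio of its largest and smallest singular values.

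\begin{lemma}\label{lem:projective}
Let $f\in\mathcal B$. At every point of the unit sphere, some derivative of $f$ of order at most three is $\gtrsim1$. For every $\gamma\in GL_3(\R)$, there is a point of the sphere at which all such derivatives of $f\circ\gamma$ are $\lesssim\|f\circ\gamma\|/\cond\gamma$. In particular,
\[
\dist(f\circ\gamma,\Sigma)\lesssim\|f\circ\gamma\|/\cond\gamma .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:separation}, at any point of the sphere all but at most three linear factors of $f_0$ are $\gtrsim1$. This gives the first claim for $f_0$, and so for $f$.

After orthogonal changes of coordinates $X_1,X_2,X_3$, we may assume that $\gamma$ is diagonal, with entries $\gamma_1\ge\gamma_2\ge\gamma_3>0$. By the first claim, $f$ has a coefficient $\gtrsim1$ at a monomial divisible by $X_1^{d-3}$. So $\|f\circ\gamma\|\gtrsim\gamma_1^{d-3}\gamma_3^3$. The coefficients of $f\circ\gamma$ at the monomials divisible by $X_3^{d-3}$ are $\lesssim\gamma_3^{d-3}\gamma_1^3$. This gives the second claim at $(0,0,1)$. Deleting these monomials produces a form in $\Sigma$.
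\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\emph{Construction.} Let $\varphi(s)>0$, and move the lines to $\ell_i'=\ell_i+\varphi(s)\delta_i^\sharp$. For $p\in T$, the new value of $\Delta_p$ is
\[
\varphi(s)\big((W\lambda)_p+\Os(\eta)\big),
\]
which has sign $\sigma_p$. So the new arrangement has only double points. Each $p\in T$ has become a small triangle, inside which $\sigma_pH_p>0$. Consider
\[
f'_\xi=\prod_i\ell_i'\cdot\Big(1+\xi\sum_{i<j}\frac{\varsigma_{ij}}{\ell_i'\ell_j'}\Big),\qquad\varsigma_{ij}=\pm1 .
\]
At a node take $\varsigma_{ij}=\sigma_q$. At the vertices of a small triangle, choose the signs so that the triangle is cut off as an oval. All double points are smoothed to first order in $\xi$. So $f'_\xi$ is nonsingular of type $\sigma$ for small $\xi>0$. Let $\KK(s)$ be its class.

The signs $\varsigma_{ij}$ do not depend on $s$, and $\xi$ can be chosen uniformly on compact sets. Hence $\KK(s)$ is locally constant in $s$. The order of the slopes and the signs of all $\Delta_p$ are also independent of $s$. So all these curves are isotopic in $\RP^2$.

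\emph{Proof of \textup{(3)}.} Round the coefficients of the $\ell_i'$ to rational numbers, finely enough that the slopes stay distinct and no $\Delta_p$ vanishes along the way. Polynomially many digits suffice, and the class does not change. Now $\mathcal D(f'_\xi)$ is a nonzero polynomial in $\xi$, with rational coefficients of polynomial length. By Cauchy's bound it has no root in $(0,2^{-b}]$, for some polynomially bounded $b$. Take $\xi=2^{-b}$ and clear denominators.

\emph{Proof of \textup{(1)}.} For a component $Z$ of $\{\varphi>0\}$, let $\mathcal C(Z)$ be the set of forms $\pm(f_s+g)\circ\gamma$, where $s\in Z$, $\gamma\in GL_3(\R)$, and $g$ satisfies the hypotheses of Proposition~\ref{prop:trap}. We show that $\mathcal C(Z)$ is open and closed in the set of nonsingular forms.

It is open because $\Theta$ is a local diffeomorphism, $s$ is interior to $S$, and $\|g\|\lesssim\eta$ by Proposition~\ref{prop:trap}.

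Let a sequence $\pm(f_{s_j}+g_j)\circ\gamma_j$ in $\mathcal C(Z)$ converge to a nonsingular form. By Lemma~\ref{lem:projective}, $\cond\gamma_j$ is bounded. Comparing norms, the $\gamma_j$ stay in a compact subset of $GL_3(\R)$. Pass to a limit $(\gamma,s,g)$. The form $f_s+g$ is nonsingular, so it has type $\sigma$. By Proposition~\ref{prop:trap}, $\varphi(s)>0$. Hence $s\in Z$, and $\mathcal C(Z)$ is closed.

Thus $\mathcal C(Z)$ is a union of rigid isotopy classes. Let $s\in Z$. For small $\xi$ we have $f'_\xi=\Theta(\gamma,s',g)$, with
\[
|\gamma-\Id|+|s'-s|+\|g\|\lesssim\varphi(s).
\]
Since $|\nabla\varphi|\le\eta$, the function $\varphi$ is positive on the segment $[s,s']$, and so $s'\in Z$. Moving $\gamma$ linearly to $\Id$ shows that $f_{s'}+g$ has type $\sigma$. Hence $\KK(s)\subset\mathcal C(Z)$. Now (1) follows from Proposition~\ref{prop:trap} and Lemma~\ref{lem:oval}.

\emph{Proof of \textup{(2)}.} Here $d$ is even. Suppose that $\mathcal C(Z)$ meets $\mathcal C(Z')$, so that
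\[
(f_s+g)\circ\gamma=\pm(f_{s'}+g').
\]
The first two claims of Lemma~\ref{lem:projective} give $\cond\gamma\lesssim1$. Hence $\|\gamma^{\pm1}\|\lesssim1$, and $f_0\circ\gamma=\pm f_0+\Os(\eta)$. On each line of the arrangement, some linear factor of $f_0\circ\gamma$ is therefore $\Os(\eta^{1/d})$. So $\gamma$ permutes the lines up to an error $\Os(\eta^{1/d})$. By Lemma~\ref{lem:separation}, the permutation $\pi$ preserves $T$.

A line of $I$ lies in at least $R/2-3$ triples. A line outside $I$ lies in at most $R/3+2$ triples with two lines of $I$, and in at most $R/10$ others. Hence $\pi(I)=I$.

Whenever $a,a+1,b,b+1$ and $c=-a-b-1$ are distinct elements of $I$, the triples $\{a+1,b,c\}$ and $\{a,b+1,c\}$ give
\[
\pi(a+1)-\pi(a)=\pi(b+1)-\pi(b).
\]
These relations connect all $a\in[-R,R]$, so $\pi$ is affine on $I$. The reflection $a\mapsto1-a$ does not preserve zero sums. So $\pi$ is the identity on $I$.

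It follows that $\gamma$ is within $\Os(\eta^{1/d})$ of a scalar matrix. Since $d$ is even, the sign above is $+$ and we may take this matrix to be $\Id$. The injectivity of $\Theta$ gives $s=s'$, so $Z=Z'$.\qed

\section{Consequences for the rigid isotopy problem}\label{sec:consequences}

Both main theorems use a \emph{squaring chain}. Start with the link $t_0=1$, and pass it through $j$ gates in succession. By \eqref{eq:gate}, and since $\Lambda$ is large, a gate at scale $k$ turns $t_i$ into $t_{i+1}$ with
\[
c\,t_i^2/k\le|t_{i+1}|\le t_i^2/4 .
\]
One more link gives the displacement $\eta:=|t_j|$. It satisfies
\begin{equation}\label{eq:eta}
2^{-O(d2^j)}\le\eta\le2^{-2^j}.
\end{equation}
The chain uses $O(j)$ scales.

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Fix $h$. Take the program with no inputs whose output is $\varphi=\eta$, with $j=\lfloor c_1d\rfloor$. If $c_1>0$ is small, it needs fewer than $d$ lines. Increasing $J$ by one adds $2r+2$ lines, and the allowed choices of $I$ have $2r+4$ consecutive sizes. So we can arrange to have exactly $d$ lines. For large $d$ the program is admissible, by \eqref{eq:eta}.

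Let $\KK$ be the class given by Theorem~\ref{thm:main}. Up to sign, its members are the forms $f\circ\gamma$ described in part (1) of that theorem.

(1) The form $f_0\circ\gamma$ lies in $\Sigma$, so
\[
\dist(f\circ\gamma,\Sigma)\lesssim\eta\,(\cond\gamma)^d\,\|f\circ\gamma\| .
\]
Combining this with Lemma~\ref{lem:projective}, we get $\dist(f\circ\gamma,\Sigma)\lesssim\eta^{1/(d+1)}\|f\circ\gamma\|$.

(2) The images under $\gamma^{-1}$ of the small ovals of $f$ have diameter $\lesssim\eta(\cond\gamma)^2$. On the other hand, use the coordinates from the proof of Lemma~\ref{lem:projective}. The triple points $(-1,0)$, $(-4,0)$ and $(-7,6)$ are not collinear. So at one of them, normalized to the unit sphere, $|X_3|\gtrsim1$. The map $\gamma^{-1}$ sends the corresponding oval and its interior to within $\Os(1/\cond\gamma)$ of the line $X_1=0$. By one of the two estimates, the interior of the image contains no disk of radius larger than $\Os(\eta^{1/3})$.

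(3) Let $f'\in\KK$ have integer coefficients. Then $\mathcal D(f')\ge1$, while $\mathcal D$ vanishes on $\Sigma$. By the mean value theorem and (1),
\[
1\lesssim\eta^{1/(d+1)}\|f'\|^{O(d^2)} .
\]

Since $\eta\le2^{-2^{j}}$, all three claims hold with $c=c_1/2$ when $d$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pspace}]
By Proposition~\ref{prop:upper}, only hardness remains. Gopalan, Kolaitis, Maneva and Papadimitriou \cite{GKMP} proved that the following problem is $\PSPACE$-complete. Given a $3$-CNF formula and two satisfying assignments, decide whether they are joined by a sequence of satisfying assignments that changes one variable at a time. We may assume that no clause contains a variable together with its negation, and that the length $n_0$ of the formula is large.

\emph{A system of quadrics.} For each Boolean variable take real variables $x_i,y_i$, and for each clause $C$ take a real variable $z_C$. Let $\Lambda_{C,1},\Lambda_{C,2},\Lambda_{C,3}$ be the forms $1\mp x_i$ that vanish when the literals of $C$ are true, with $x_i=1$ standing for true. Let $Q_1,Q_2,\dots$ be the polynomials
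\[
x_i^2+y_i^2-1,\qquad y_iy_{i'}\ \ (i\ne i'),\qquad z_C-\Lambda_{C,1}\Lambda_{C,2},\qquad z_C\Lambda_{C,3}.
\]
Put $P=1-10^6\sum Q_\nu^2$. Each satisfying assignment gives a point of $\{P=1\}$. Two satisfying assignments that differ in one variable are joined in $\{P=1\}$, by a half circle in the coordinates $(x_i,y_i)$.

On $\{P\ge-1\}$ we have $|Q_\nu|\le0.0015$. So all coordinates are at most $5$ in absolute value, and $|x_i|\ge0.99$ for all but at most one $i$. Call $v\in\{\pm1\}^{\{i\}}$ a \emph{rounding} of a point of this set if $v_ix_i\ge-1/2$ for all $i$. A point has either one rounding or two adjacent ones, and nearby points share a rounding.

Every rounding satisfies the formula. Otherwise $\Lambda_{C,1}\Lambda_{C,2}\Lambda_{C,3}\ge1/8$ for some clause $C$, whereas this product is less than $0.005$. Hence two assignments are joined by a sequence if and only if their points are connected in $\{P=1\}$, and also if and only if they are connected in $\{P\ge-1\}$.

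\emph{The program.} Use a squaring chain of length $j=\lceil C_1\log n_0\rceil$ to produce $\eta$. Take one input for each real variable. Homogenize the polynomials $1,Q_1,Q_2,\dots$ with $\eta$. Twice each of the resulting quadratic forms is an integer combination of squares of integer linear forms.

Give the gates the first available scales. Follow each gate outside the chain, at scale $k_i$, by $\Lambda i$ doubling links. The resulting operation is
\[
t\mapsto\kappa't^2(1+O(t)),\qquad\kappa'=\kappa/(23\cdot2^h),
\]
with the same $\kappa'$ for all gates. Two layers of this operation and of links, with a final change of sign if needed, compute
\[
\varphi(s)=4|\kappa'|^3\,\eta^4\big(P(s/\eta)+\Os(\eta)\big)\qquad(s\in S).
\]
We also have $|\nabla\varphi|\lesssim\eta^3$ on $S$.

Take $J$ minimal, and take $I$ and the least $h$ for which Theorem~\ref{thm:main}(2) applies. For large $n_0$ we have $d\le n_0^{C_2}$, where $C_2$ does not depend on $C_1$. By \eqref{eq:eta}, a large constant $C_1$ gives $\eta\le2^{-d^K}$, while $\log(1/\eta)$ remains polynomial in $n_0$. The program is then admissible, and
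\[
\eta\cdot\{P=1\}\ \subset\ \{\varphi>0\}\ \subset\ \eta\cdot\{P\ge-1\}.
\]

Let $s,s'$ be $\eta$ times the points of the two given assignments. They lie in the same component of $\{\varphi>0\}$ if and only if the assignments are joined by a sequence. By Theorem~\ref{thm:main}, this happens if and only if $\KK(s)=\KK(s')$. Since $\varphi(s),\varphi(s')\gtrsim\eta^4$, integer forms in these two classes can be computed in polynomial time. The two curves are isotopic in $\RP^2$.
\end{proof}

\begin{thebibliography}{GKMP09}

\bibitem[BGS74]{BGS}
S.~A. Burr, B.~Gr\"unbaum and N.~J.~A. Sloane.
The orchard problem.
\emph{Geom. Dedicata} 2 (1974), 397--424.

\bibitem[BPR96]{BPR}
S.~Basu, R.~Pollack and M.-F. Roy.
On the combinatorial and algebraic complexity of quantifier elimination.
\emph{J. ACM} 43 (1996), 1002--1045.

\bibitem[Bru21]{Brusotti}
L.~Brusotti.
Sulla ``piccola variazione'' di una curva piana algebrica reale.
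\emph{Rend. Accad. Lincei} (5) 30 (1921), 375--379.

\bibitem[Can88]{Canny}
J.~Canny.
Some algebraic and geometric computations in PSPACE.
\emph{Proc. 20th ACM Symposium on Theory of Computing} (1988), 460--467.

\bibitem[CKS18]{CKS}
F.~Cucker, T.~Krick and M.~Shub.
Computing the homology of real projective sets.
\emph{Found. Comput. Math.} 18 (2018), 929--970.

\bibitem[Cra67]{Crapo}
H.~H. Crapo.
A higher invariant for matroids.
\emph{J. Combinatorial Theory} 2 (1967), 406--417.

\bibitem[DL18]{DL}
D.~N. Diatta and A.~Lerario.
Low degree approximation of random polynomials.
arXiv:1812.10137.

\bibitem[Eri19]{Erickson}
J.~Erickson.
Optimal curve straightening is $\exists\R$-complete.
arXiv:1908.09400.

\bibitem[GKMP09]{GKMP}
P.~Gopalan, P.~G. Kolaitis, E.~Maneva and C.~H. Papadimitriou.
The connectivity of Boolean satisfiability: computational and structural dichotomies.
\emph{SIAM J. Comput.} 38 (2009), 2330--2355.

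\bibitem[GPS90]{GPS}
J.~E. Goodman, R.~Pollack and B.~Sturmfels.
The intrinsic spread of a configuration in $\R^d$.
\emph{J. Amer. Math. Soc.} 3 (1990), 639--651.

\bibitem[GT13]{GT}
B.~Green and T.~Tao.
On sets defining few ordinary lines.
\emph{Discrete Comput. Geom.} 50 (2013), 409--468.

\bibitem[GW11]{GW}
D.~Gayet and J.-Y. Welschinger.
Exponential rarefaction of real curves with many components.
\emph{Publ. Math. IH\'ES} 113 (2011), 69--96.

\bibitem[Kha81]{Kharlamov}
V.~M. Kharlamov.
Rigid isotopy classification of real plane curves of degree 5.
\emph{Funct. Anal. Appl.} 15 (1981), 73--74.

\bibitem[KKP$^+$17]{Sextics}
N.~Kaihnsa, M.~Kummer, D.~Plaumann, M.~Sayyary Namin and B.~Sturmfels.
Sixty-four curves of degree six.
arXiv:1703.01660.

\bibitem[Mac16]{Macaulay}
F.~S. Macaulay.
\emph{The Algebraic Theory of Modular Systems}.
Cambridge University Press, 1916.

\bibitem[Mn\"e88]{Mnev}
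N.~E. Mn\"ev.
The universality theorems on the classification problem of configuration varieties and convex polytopes varieties.
\emph{Lecture Notes in Math.} 1346, Springer, 1988, 527--543.

\bibitem[Nab91]{Nabutovsky}
A.~Nabutovsky.
Smoothing of real algebraic hypersurfaces by rigid isotopies.
\emph{Ann. Inst. Fourier} 41 (1991), 11--25.

\bibitem[Nik79]{Nikulin}
V.~V. Nikulin.
Integer symmetric bilinear forms and some of their geometric applications.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.} 43 (1979), 111--177.

\bibitem[OK00]{OK}
S.~Yu. Orevkov and V.~M. Kharlamov.
Asymptotic growth of the number of classes of real plane algebraic curves when the degree increases.
arXiv:math/0002213.

\bibitem[Raf14]{Raffalli}
C.~Raffalli.
Distance to the discriminant.
arXiv:1404.7253.

\bibitem[Rok78]{Rokhlin}
V.~A. Rokhlin.
Complex topological characteristics of real algebraic curves.
\emph{Russian Math. Surveys} 33:5 (1978), 85--98.

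\bibitem[RW81]{RW}
B.~Roth and W.~Whiteley.
Tensegrity frameworks.
\emph{Trans. Amer. Math. Soc.} 265 (1981), 419--446.

\bibitem[Vak06]{Vakil}
R.~Vakil.
Murphy's law in algebraic geometry: badly-behaved deformation spaces.
\emph{Invent. Math.} 164 (2006), 569--590.

\bibitem[Zas75]{Zaslavsky}
T.~Zaslavsky.
Facing up to arrangements: face-count formulas for partitions of space by hyperplanes.
\emph{Mem. Amer. Math. Soc.} 154 (1975).

\end{thebibliography}

\end{document}
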